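# Fitting a Sobolev Function to Data in the Full Range of Exponents

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper gives an algorithm that fits a Sobolev function of nearly least norm to $N$ arbitrary data points in $O(N\log N)$ operations. It applies to functions with $m$ derivatives in $L^p(\mathbb R^n)$ whenever $1<p<\infty$ and $mp>n$. Such algorithms were known for $p>n$, a range that leaves out the Hilbert space case $p=2$ in every dimension $n\ge2$.

We begin with notation. Fix integers $m,D\ge1$ and $n\ge2$, and an exponent $1<p<\infty$ with $mp>n$. Let $\mathbb X$ be either $W^{m,p}(\mathbb R^n,\mathbb R^D)$ or the homogeneous space $L^{m,p}(\mathbb R^n,\mathbb R^D)$, whose seminorm is $\|\nabla^mF\|_{L^p}$. Functions in $\mathbb X$ are continuous. Constants $c,C,C_1,\dots$ depend only on $m,n,p,D$. Throughout, $E\subset\mathbb R^n$ is a set of $N\ge2$ points.

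Our computer works with exact real numbers. Arithmetic, comparisons, powers, logarithms, integer parts and memory access each cost one operation. So does finding the smallest dyadic interval that contains two given numbers in $[0,1)$. To *compute a function* $F$ is to build a data structure that returns the derivatives of $F$ up to order $m-1$, at any requested point, in $C\log N$ operations.

The finiteness principles of Fefferman, Israel and Luli [9] were proved with a view to efficient algorithms, such as those of Fefferman and Klartag [10] for $C^m(\mathbb R^n)$. For Sobolev spaces, the same authors proved the following in [8], building on [7, 14].

**Theorem 1** (Fefferman–Israel–Luli)**.** *Suppose $p>n$ and $D=1$. Given $f:E\to\mathbb R$, one can compute an interpolant of $f$ whose norm in $\mathbb X$ is within a factor $C$ of the least possible, using $CN\log N$ operations and storage $CN$.*

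These works attach a convex set of $(m-1)$-jets to each point of $E$ and argue by induction on sets of multiindices. When $p\le n$, a function in $\mathbb X$ need not have an $(m-1)$-jet at a given point. Already the planar case is delicate; see [5, 6, 17] for work on extension in this range. We know of no earlier near-linear algorithm for arbitrary $E$ at any exponent $p\le n$.

We remove the restriction on $p$.

**Theorem 2.** *Theorem 1 holds for all $1<p<\infty$ with $mp>n$.*

The method also solves the problem of selection from affine subspaces.

**Theorem 3.** *For each $x\in E$, let $K(x)\subset\mathbb R^D$ be an affine subspace. Using $CN\log N$ operations and storage $CN$, one can compute $F\in\mathbb X$ with $F(x)\in K(x)$ for all $x\in E$, whose norm is within a factor $C$ of the least possible.*

For $p=2$ we obtain a solver for the dense linear systems of kernel interpolation and Gaussian process regression. Nothing is assumed about the distribution of the points.

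**Theorem 4.** *Let $\mathsf k$ be the reproducing kernel of $W^{m,2}(\mathbb R^n)$, $2m>n$, for some equivalent Hilbert norm. Let $0\le\lambda\le1$, and set*
$$G=\big(\mathsf k(x,y)\big)_{x,y\in E}+\lambda I,\qquad \|a\|_G^2=a^TGa .$$
*Let $h$ be the smaller of $1$ and the least distance between points of $E$, and put $\tau=\lambda+h^{2m-n}$. Given $b\in\mathbb R^N$ and $0<\epsilon<1/2$, one can compute $a\in\mathbb R^N$ with*
$$\|a-G^{-1}b\|_G\le\epsilon\,\|G^{-1}b\|_G,$$
*using $C\log(1/\epsilon)$ multiplications by $G$ and $CN\log(2+N/\tau)\log(1/\epsilon)$ other operations. Here $C$ depends also on $\mathsf k$.*

This covers the Matérn kernels of smoothness $\nu=\frac12,1,\frac32,\dots$ in every dimension: place $E$ in a space $\mathbb R^{n'}$, $n'\ge2$, for which $\nu+n'/2$ is an integer. For such kernels the multiplications by $G$ are the task for which fast multipole methods [4, 12] are designed. The near-linear guarantees known to us for solving the system, such as [18], assume that the points are distributed homogeneously.

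Theorems 2 and 3 are special cases of a result that allows errors in the data. Suppose that for each $x\in E$ we are given a vector $f(x)\in\mathbb R^D$, an orthonormal basis $\xi_1(x),\dots,\xi_D(x)$, and tolerances $\sigma_i(x)\in[0,\infty]$. Set
$$[y]_x=\sum_{i=1}^D\frac{|\xi_i(x)\cdot y|}{\sigma_i(x)},\qquad 
\mathcal J(F)=\Big(\|F\|_{\mathbb X}^p+\sum_{x\in E}[F(x)-f(x)]_x^p\Big)^{1/p}.$$
Here $0/0=0$, $a/\infty=0$, and $a/0=\infty$ for $a>0$.

**Theorem 5.** *The set $E$ can be preprocessed in $CN\log N$ operations. After that, given $f$, $\xi_i$ and $\sigma_i$, one can compute in $CN$ operations a function $F\in\mathbb X$ and a number $M$ such that*
$$c\,\mathcal J(F)\le M\le C\inf\mathcal J .$$
*The storage used is $CN$.*

Tolerances in $\{0,\infty\}$ give Theorems 2 and 3.

We sketch the proof. We replace the induction on multiindices by an induction on the number of points. Each subset $Z\subset E$ determines a decomposition of $\mathbb R^n$ into at most $C\#Z$ cells. An *$A$-model* on $Z$ describes the fitting problem for all of $E$, up to a factor $A$, using boundedly many polynomials per cell. These polynomials approximate $F$ in the mean, so jets at points are not needed. What we keep from the shape fields of [9] is that local solutions can be patched by a partition of unity without violating the constraints.

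Let $Z'$ consist of every $k$-th point of $Z$. By solving local problems of size $k^C$, we turn an $A$-model on $Z$ into a $CA$-model on $Z'$. A problem for the first model then reduces to $(CA)^C$ problems for the second. The key point is that **this number does not depend on $k$**. The constants $A$ grow geometrically from one level to the next, but we may let $k$ grow faster, and the total work is then linear in $N$.

Some limits of the result should be stated. We do not treat general convex sets $K(x)$ or the constraint $F\ge0$, both of which appear in [9]. Our $F$ is not claimed to depend linearly on $f$, whereas that of [8] does. We make no attempt to obtain practical constants.

The extension problem goes back to Whitney [22], and our use of well-separated pairs to control a Calderón–Zygmund decomposition follows [10]. Several other ideas come from numerical analysis:

- coarse spaces built from local problems and a partition of unity [20];
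- recursion with inner iterations [2, 15, 19];
- the fictitious space argument [16], used in Section II.5;
- subspace correction for convex minimization [21].

The choice of basis in Lemma 5 is the procedure of Betke and Henk [3].

# Part I. Cells and Models

## I.1 Notation and Preliminaries

In Parts I and II, $E\subset[0,1)^n$ carries data as in Theorem 5. On $\mathbb R^n$ we use the maximum norm, so the ball $B(x,r)$ is a cube. Elsewhere $|\cdot|$ is the Euclidean norm. A cube $Q$ has center $x_Q$, sidelength $\delta_Q$, and concentric dilates $aQ$. Dyadic cubes and their dilates are half-open. Two disjoint cubes *touch* if their closures meet. An *annulus* is a set $\{a\le|x-z|\le b\}$ with $0<2a\le b\le\infty$.

We write $a\approx b$ if $ca\le b\le Ca$. "Boundedly many" means at most $C$. We set $\gamma=m-n/p>0$ and $p'=p/(p-1)$. Let $\mathcal P$ be the space of $\mathbb R^D$-valued polynomials of degree less than $m$. For $F\in W^{m,p}_{loc}(\mathbb R^n,\mathbb R^D)$, put
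$$\|F\|_\Omega=\|\nabla^mF\|_{L^p(\Omega)},\qquad |F|_Q=\delta_Q^{-m}\|F\|_{L^p(Q)} .$$

Let $\Omega$ be a cube or a bounded annulus of diameter $r$, and let $Q\subset\Omega$ be a cube with $\delta_Q\ge cr$. We use the Poincaré inequality in the form
$$\sum_{i\le m}r^{i-m}\|\nabla^iF\|_{L^p(\Omega)}\le C\big(\|F\|_\Omega+|F|_Q\big),\qquad \min_{P\in\mathcal P}|F-P|_Q\le C\|F\|_Q. \tag{1}$$
The constant does not depend on the size of the hole, because annuli are uniformly John domains when $n\ge2$. If $\Omega$ is a cube, then also
$$\sup_\Omega|F|\le Cr^\gamma\big(\|F\|_\Omega+|F|_Q\big). \tag{2}$$

A *Euclidean seminorm* is one of the form $v\mapsto|Lv|$ with $L$ linear. For $P\in\mathcal P$, the quantity $|P|_Q$ is comparable to the length of the vector $(\delta_Q^{|\alpha|-\gamma}\partial^\alpha P(x_Q))_{|\alpha|<m}$. In computations we always make this replacement. A sum of boundedly many Euclidean seminorms is comparable to the square root of the sum of their squares, which is again Euclidean.

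We recall three tools from computational geometry. Each requires $C\#Z\log\#Z$ operations and storage $C\#Z$ for a finite set $Z\subset[0,1)^n$.

**(T1)** The *Morton order* is a total order on $[0,1)^n$ in which every dyadic subcube is an interval; two points can be compared in $C$ operations [13]. Sort $Z$ in this order and store bounding boxes in a balanced tree. For dyadic $Q$ and a fixed odd integer $a$, we can then find the cardinality and the bounding box of $Z\cap aQ$ in $C\log\#Z$ operations.

**(T2)** One can list $C\#Z$ pairs $(a,b)$ of points of $Z$ with the following property. For all distinct $y,z\in Z$, some listed pair satisfies $|y-a|+|z-b|\le|y-z|/2$ [4].

**(T3)** One can build a structure that returns, in $C\log\#Z$ operations, the distance from a given point to its second nearest point of $Z$, up to a factor $2$ [1].

## I.2 Calderón–Zygmund Decomposition

Let $Z\subset E$ with $\#Z\ge2$. The *CZ cubes* of $Z$ are the maximal dyadic cubes $Q$ with $\#(Z\cap101Q)\le1$. They partition $\mathbb R^n$.

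Let $\rho(x)$ be the distance from $x$ to its second nearest point of $Z$. This function is $1$-Lipschitz. For a CZ cube we have $50.5\,\delta_Q\le\rho(x_Q)\le101.5\,\delta_Q$, hence
$$44\,\delta_Q\le\rho\le108\,\delta_Q\quad\text{on }13Q. \tag{3}$$
Touching CZ cubes therefore differ in size by at most a factor $2$. If $R$ equals or touches $Q$, then $Q\subset5R\subset13Q$, up to boundaries.

There are infinitely many CZ cubes, so we group them. Let $\Lambda=10001$. A CZ cube $Q$ is *thin* if $\operatorname{diam}(Z\cap\Lambda Q)\le\delta_Q$, and *thick* otherwise. If $Q$ is thin, we call $S=Z\cap\Lambda Q$ its *cluster*. It has at least two points and lies in $B(x_Q,103\delta_Q)$. It follows that touching thin cubes have the same cluster.

A *tube* is the family of all thin cubes with a given cluster. A *cell* is either a tube or a single thick cube.

Let $\omega$ be a tube with cluster $S$. Let $z$ be the center of the bounding box of $S$, and put $d=\operatorname{diam}S$ and $g=\operatorname{dist}(z,Z\setminus S)\le\infty$. For $Q\in\omega$, (3) gives
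$$d\le\delta_Q\le g/4800,\qquad 43\,\delta_Q\le|x-z|\le109\,\delta_Q\ \text{ for }x\in13Q. \tag{4}$$
For a large constant $C_1$, call $\{C_1d\le|x-z|\le g/C_1\}$ the *middle* of $\omega$. It has the following property.

**(5)** *Suppose $Z'\subset Z$ contains at least two points of $S$. Then every CZ cube of $Z'$ that meets the middle is thin for $Z'$, with cluster $S\cap Z'$.*

Indeed, by (3) such a cube has sidelength comparable to its distance from $z$. So its sidelength is at least $d$, and its $\Lambda$-dilate contains $S$ and misses $Z\setminus S$.

Let $r_-$ and $r_+$ be the infimum and supremum of the sidelengths in $\omega$. By (4), and (5) with $Z'=Z$, we have $r_-\approx d$ and $r_+\approx g$. We attach a connected region to each cell:
$$\omega^*=\{40r_-\le|x-z|\le110r_+\}\ \text{ for a tube},\qquad \omega^*=13Q\ \text{ for a thick cube }Q.$$
In both cases $13Q\subset\omega^*$ for all $Q\in\omega$. For a tube, $\omega^*\subset\{40d\le|x-z|\le g/40\}$. Hence $\omega^*$ misses $Z$, and $\rho(x)\approx|x-z|$ on $\omega^*$.

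The *ports* of a cell $\omega$ are the thick cubes that belong to $\omega$ or touch a cube of $\omega$. They form a set $\mathcal N(\omega)$, and $5R\subset\omega^*$ for each port $R$. Two cells are *adjacent* if they contain touching cubes. This makes the set of cells into a graph, in which no two tubes are adjacent.

**Lemma 1.**

**(a)** *A tube has boundedly many ports. Each has sidelength $\approx r_-$ or $\approx r_+$. The first case occurs, and so does the second if $r_+<\infty$.*

**(b)** *The graph of cells has bounded degree and at most $C\#Z$ vertices.*

**(c)** *The graph, the ports and the regions $\omega^*$ can be computed in $C\#Z\log\#Z$ operations. After that, the CZ cube and the cell containing a given point can be found in $C\log\#Z$ operations.*

**Proof.** (a) By (5), a port does not meet the middle. By (4), its sidelength is comparable to its distance from $z$. This gives the bounds on size and number.

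Follow a segment from $z$ to the center of a smallest cube of $\omega$. Where the segment first reaches $\omega$, a cube of $\omega$ touches a cube outside $\omega$. The latter is thick and has size $\approx r_-$. If $r_+<\infty$, a ray leading outward from a largest cube of $\omega$ gives a port of size $\approx r_+$ in the same way.

(b) The degree bound follows from (a). For a thick cube $Q$, the set $Z\cap\Lambda Q$ contains two points at distance $\approx\delta_Q$. So some pair $(a,b)$ from (T2) satisfies $|a-b|\approx\delta_Q$ and $|a-x_Q|\le C\delta_Q$. Each pair accounts for boundedly many dyadic cubes. Every tube is adjacent to a thick cube, so the number of cells is at most $C\#Z$.

(c) By (T1), we can test whether a dyadic cube is a CZ cube, and whether it is thin. Test the candidates found in (b), and then the dyadic cubes of comparable size that touch the thick ones. A tube is identified by the bounding box of its cluster, and it is unbounded exactly when the cluster is $Z$. Finite values of $r_\pm$ are found by boundedly many tests near the smallest and largest ports. To locate a point, estimate $\rho$ by (T3) and test the boundedly many cubes allowed by (3). ∎

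For each cell we fix a *top cube* $Q_\omega$. This is the cell itself if it is thick, and a largest port if it is a tube. Put $r_\omega=\delta_{Q_\omega}$ if $\omega^*$ is bounded, and $r_\omega=\infty$ otherwise. Then $\operatorname{diam}\omega^*\approx r_\omega$.

Finally, take piecewise polynomial $C^m$ bumps $\psi_Q\ge0$, equal to $1$ on $Q$ and supported in $\frac98Q$. Set
$$\theta_\omega=\sum_{Q\in\omega}\psi_Q\Big/\sum_Q\psi_Q .$$
Then $\theta_\omega\ge0$ and $\sum_\omega\theta_\omega=1$. On a CZ cube $Q$ we have $|\nabla^i\theta_\omega|\le C\delta_Q^{-i}$ for $i\le m$. Say that $\omega$ is *active on $Q$* if it contains $Q$ or a cube touching $Q$. In that case $Q\subset\omega^*$. Otherwise $\theta_\omega=0$ on $Q$.

## I.3 Thinning the Set

Let $Z'\subset Z$ with $\#Z'\ge2$. Primes denote objects attached to $Z'$. We have $\rho'\ge\rho$, and each CZ cube of $Z$ lies in a CZ cube of $Z'$.

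**Lemma 2.**

**(a)** *For each cell $\omega$ of $Z$, the region $\omega^*$ meets boundedly many cells of $Z'$.*

**(b)** *If a thick cube $R'$ of $Z'$ contains a cube of $\omega$, then $r_\omega\le C_2\delta_{R'}$.*

**(c)** *Suppose $Z'$ consists of every $k$-th point of $Z$ in the Morton order, starting with the first. Then each cell of $Z'$ contains at most $Ck^3$ thick cubes of $Z$.*

**Proof.** (a) If a set $\Omega$ has diameter at most $C\inf_\Omega\rho'$, then by (3) it meets boundedly many CZ cubes of $Z'$. This applies to $\omega^*$ when $\omega$ is thick. It also applies when $\omega$ is a tube with $\#(S\cap Z')\le1$, since then $\rho'\ge g/2$ on $\omega^*$.

For any other tube, it applies to each of the two parts of $\omega^*$ outside the middle. By (5), the middle lies in a single cell of $Z'$.

(b) This is clear for thick $\omega$. Let $\omega$ be a tube containing $Q\subset R'$. Then $d\le\delta_Q\le\delta_{R'}$, while $Z'\cap\Lambda R'$ has diameter greater than $\delta_{R'}$. So $\Lambda R'$ contains a point of $Z\setminus S$, as well as $S$. Hence $g\le\Lambda\delta_{R'}$.

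(c) We use the following observation. If a union of boundedly many Morton intervals contains at most one point of $Z'$, then it contains at most $Ck$ points of $Z$.

Let $Q'$ be a CZ cube of $Z'$. By the observation, $\#(Z\cap3Q')\le Ck$. Boundedly many dyadic cubes $Q\subset Q'$ have $\delta_Q\ge\delta_{Q'}/\Lambda$. For every other thick cube $Q\subset Q'$, we have $\Lambda Q\subset3Q'$, and $\Lambda Q$ contains two points of $Z$ at distance $\approx\delta_Q$. So $Q'$ contains at most $Ck^2$ thick cubes of $Z$.

It remains to show that in a tube of $Z'$, at most $Ck$ cubes $Q'$ contain a thick cube of $Z$. Let $z,d,g$ refer to this tube. Discarding boundedly many cubes, we may assume $Cd\le\delta_{Q'}\le g/C$ with $C$ large.

Suppose $Z\cap\Lambda Q'\subset B(z,\delta_{Q'}/4)$. By (3) and (4), each CZ cube $Q\subset Q'$ of $Z$ then has $\delta_Q\ge\delta_{Q'}/2$, and so it is thin.

Otherwise there is a point $y\in Z$ with $|y-z|\approx\delta_{Q'}$ and $4d\le|y-z|\le g/10$. Each such $y$ accounts for boundedly many $Q'$. To count these points, cover $\{|y-z|\le g/10\}$ by boundedly many dyadic cubes inside $B(z,g/2)$, using $[0,1)^n$ if $g=\infty$. Then remove boundedly many dyadic cubes inside $B(z,3d)$ that cover the cluster. What remains contains all the points $y$ and no point of $Z'$. By the observation, there are at most $Ck$ points $y$. ∎

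Take $Z'=Z$ in (a). Since $\omega^*$ is connected, it is covered by cells at bounded graph distance from $\omega$. Hence *the regions $\omega^*$ have bounded overlap*.

## I.4 Models

Let $V(Z)$ be the vector space of all $v=(t,(P_R))$, where $t\in\mathbb R$ and there is one $P_R\in\mathcal P$ for each thick cube $R$. Define
$$\mathcal E_\Omega(F,t)^p=\|F\|_\Omega^p+\sum_{x\in E\cap\Omega}[F(x)-tf(x)]_x^p,\qquad \mathcal E=\mathcal E_{\mathbb R^n}.$$
Note that the sum runs over $E$, not over $Z$. The variable $t$ serves to make the problem homogeneous. Set
$$e_\omega(F,v)^p=\mathcal E_{\omega^*}(F,t)^p+\sum_{R\in\mathcal N(\omega)}|F-P_R|_R^p,\qquad e(F,v)^p=\mathcal E(F,t)^p+\sum_R|F-P_R|_R^p .$$
By bounded overlap and by (1),
$$\sum_\omega e_\omega(F,v)^p\le Ce(F,v)^p,\qquad \|F-P_{Q_\omega}\|_{L^p(\omega^*)}\le Cr_\omega^m\,e_\omega(F,v)\ \text{ if }r_\omega<\infty. \tag{6}$$
Also by (1):

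**(7)** *Given $F$ and $t$, there is $v=(t,(P_R))$ with $e(F,v)\le C\mathcal E(F,t)$.*

**Lemma 3** (Patching)**.** *Let $\Omega$ be a union of CZ cubes, and let $\mathcal S$ be a family of cells that includes all those active on cubes of $\Omega$. Given $v$ and functions $F_\omega$ for $\omega\in\mathcal S$, put $e_\omega=e_\omega(F_\omega,v)$ and $F=\sum_{\mathcal S}\theta_\omega F_\omega$. Write $\omega(Q)$ for the cell containing $Q$. Then*
$$\sum_{Q\subset\Omega}\ \sum_{\omega\text{ active on }Q}\ \sum_{i\le m}\Big(\delta_Q^{i-m}\|\nabla^i(F_\omega-F_{\omega(Q)})\|_{L^p(Q)}\Big)^p\le C\sum_{\mathcal S}e_\omega^p, \tag{8}$$
$$\mathcal E_\Omega(F,t)^p+\sum_{Q\subset\Omega}|F-F_{\omega(Q)}|_Q^p\le C\sum_{\mathcal S}e_\omega^p. \tag{9}$$
*In particular, if $\Omega=\mathbb R^n$, then $e(F,v)^p\le C\sum_\omega e_\omega^p$.*

**Proof.** Let $\omega\ne\omega(Q)$ be active on $Q$. One of these two cells is a thick cube $R$. It equals or touches $Q$, and it is a port of both cells. Apply (1) on $5R\supset Q$ to $F_\omega-P_R$ and to $F_{\omega(Q)}-P_R$. This bounds the corresponding terms of (8) by $C(e_\omega^p+e_{\omega(Q)}^p)$. Each cell occurs in boundedly many such terms, since $Q$ equals or touches one of its ports. This proves (8).

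On $Q$ we have $F-F_{\omega(Q)}=\sum_\omega\theta_\omega(F_\omega-F_{\omega(Q)})$. So (8) and the Leibniz rule control $\|F\|_\Omega$ and the sum in (9). For $x\in E\cap\Omega$, convexity gives
$$[F(x)-tf(x)]_x^p\le\sum_\omega\theta_\omega(x)\,[F_\omega(x)-tf(x)]_x^p ,$$
where only cells with $\theta_\omega(x)>0$ enter. For those cells $x\in\omega^*$. This proves (9). ∎

**Definition.** Let $A\ge1$. An *$A$-model* on $Z$ consists of a Euclidean seminorm $\mu_\omega$ on $V(Z)$ for each cell $\omega$. It must depend only on $t$ and on the $P_R$ with $R\in\mathcal N(\omega)$. With $\mu(v)=(\sum_\omega\mu_\omega(v)^p)^{1/p}$, we require:

**(M1)** For each $\omega$ and $v$, there is a function $F_\omega$ with $e_\omega(F_\omega,v)\le\mu_\omega(v)$.

**(M2)** For all $F$ and $v$, we have $\mu(v)\le A\,e(F,v)$.

By (M1) and Lemma 3:

**(10)** *For each $v$ there is $F$ with $e(F,v)\le C\mu(v)$.*

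## I.5 Oracles

A *block seminorm with $h$ blocks* is a seminorm $\mu(v)=(\sum_{i\le h}|L_iv|^p)^{1/p}$ on a space of dimension at most $Ch$. Each matrix $L_i$ is required to have boundedly many nonzero entries. Models are of this form.

A linear functional $\ell$ is *bounded* if $\mu^*(\ell)=\sup\{\ell(v):\mu(v)\le1\}$ is finite. A *$\kappa$-oracle* for $\mu$ is a procedure that takes a bounded $\ell$ and returns a vector $u$ with
$$\mu(u)\le1,\qquad \ell(u)\ge\mu^*(\ell)/\kappa .$$
It need not be linear.

**Lemma 4.** *Let $\kappa\ge2$. A $2$-oracle can be run using $C\kappa^C$ calls to a $\kappa$-oracle and $C\kappa^Ch$ other operations.*

**Proof.** One call either shows that $\ell=0$ or allows us to rescale so that $1\le\mu^*(\ell)\le\kappa$. Define
$$D_v(u)=\sum_i|L_iv|^{p-2}\,L_iv\cdot L_iu .$$
By Hölder's inequality, $\mu^*(D_v)=\mu(v)^{p-1}$ and $D_v(v)=\mu(v)^p$.

For Euclidean vectors $a,b$ we have
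$$|a+b|^p\le|a|^p+p|a|^{p-2}a\cdot b+C|b|^p+C|a|^{p-2}|b|^2,$$
and the last term can be omitted if $p\le2$. Let $q=\min(p,2)$ and $U(v)=\ell(v)-\mu(v)^p/p$. Summing over the blocks, we find for $\mu(u)\le1$ and $0<s\le1$ that
$$U(v+su)\ge U(v)+s\,(\ell-D_v)(u)-C(1+\mu(v))^ps^q. \tag{11}$$
Moreover $U\le\kappa^{p'}$, and $U(v)\ge0$ implies $\mu(v)^{p-1}\le p\kappa$.

Start at $v=0$. Apply the $\kappa$-oracle to $\ell-D_v$, obtaining $u$. If $(\ell-D_v)(u)>1/(4\kappa)$, replace $v$ by $v+su$ and repeat. With a suitable fixed $s=c\kappa^{-C}$, (11) shows that each step raises $U$ by at least $s/(8\kappa)$. So the process stops within $C\kappa^C$ steps.

At that point $\mu^*(\ell-D_v)\le\frac14$. Hence $\mu(v)^{p-1}\ge\mu^*(\ell)-\frac14>0$, and
$$\frac{\ell(v)}{\mu(v)}\ge\mu(v)^{p-1}-\tfrac14\ge\mu^*(\ell)-\tfrac12\ge\tfrac12\mu^*(\ell).$$
We return $v/\mu(v)$. ∎

**Lemma 5.**

**(a)** *A block seminorm with $h$ blocks has a $2$-oracle that uses $Ch^C$ operations.*

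**(b)** *Let $\Phi(u,w)$ be such a seminorm, where $u$ ranges over a space of bounded dimension. In $Ch^C$ operations one can compute a Euclidean seminorm $\eta(u)$ and a linear map $H$ such that*
$$c\,\Phi(u,Hu)\le\eta(u)\le C\min_w\Phi(u,w).$$
*The constants $c$ and $C$ do not depend on $h$.*

**Proof.** (a) The seminorm $(\sum_i|L_iv|^2)^{1/2}$ is within a factor $h^{1/2}$ of $\mu$. Its exact maximizers are found by Gaussian elimination. This gives a $2h$-oracle, to which we apply Lemma 4.

(b) Let $\varphi(u)=\min_w\Phi(u,w)$. By Gaussian elimination, find the null space $U_0$ of $\varphi$, and a linear map $H_0$ on $U_0$ with $\Phi(u,H_0u)=0$. Let $s$ be the codimension of $U_0$.

For $i=1,\dots,s$, choose a functional $\ell_i\ne0$ of $u$ that vanishes on $U_0$ and on $u_1,\dots,u_{i-1}$. It is bounded for $\Phi$. By (a), we obtain $(u_i,w_i)$ with
$$\Phi(u_i,w_i)\le1,\qquad |\ell_i(u)|\le2\,\ell_i(u_i)\,\varphi(u)\ \text{ for all }u .$$
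In particular $\ell_i(u_i)>0$, so the $u_i$ form a basis modulo $U_0$.

Write $u=u_0+\sum a_iu_i$ with $u_0\in U_0$. Applying $\ell_s$ gives $|a_s|\le2\varphi(u)$, hence $\varphi(u-a_su_s)\le3\varphi(u)$. Continuing downward, we get $|a_i|\le3^s\varphi(u)$ for all $i$. Set $\eta(u)=|a|$ and $Hu=H_0u_0+\sum a_iw_i$. ∎

# Part II. The Main Lemma

## II.1 Statement of the Main Lemma

**Main Lemma.** *Let $\mu$ be an $A$-model on $Z$, and let $2\le k<\#Z$. Let $Z'$ consist of every $k$-th point of $Z$, as in Lemma 2(c). After $C\#Z\log\#Z$ operations that depend only on $Z$ and $k$, the following hold.*

**(C1)** *A $C_0A$-model $\mu'$ on $Z'$ can be computed in $Ck^C\#Z$ operations.*

**(C2)** *A $2$-oracle for $\mu$ can be run using at most $(CA)^C$ calls to a $2$-oracle for $\mu'$, and $(CAk)^C\#Z$ other operations.*

The constants depend on neither $k$ nor $A$. To start the induction we need a model on $E$ itself.

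## II.2 The Base Case

**Lemma 6.** *Given the cells of $E$, a $C$-model on $E$ can be computed in $CN$ operations. The functions $F_\omega$ in (M1) are given by formulas whose derivatives at a point can be evaluated in $C$ operations.*

**Proof.** For each cell we write down a sum $\tilde\mu_\omega$ of boundedly many Euclidean seminorms, together with functions $F_\omega$, such that
$$e_\omega(F_\omega,v)\le C\tilde\mu_\omega(v),\qquad \tilde\mu_\omega(v)\le Ce_\omega(F,v)\ \text{ for all }F. \tag{12}$$
We then let $\mu_\omega$ be a large constant times the square root of the sum of squares of the terms. By (6), this is a $C$-model. Fix a piecewise polynomial $C^m$ function $\phi$ with $\phi(x)=1$ for $|x|\le1$ and $\phi(x)=0$ for $|x|\ge2$.

*Case 1: $\omega$ is a thick cube $Q$.* The region $13Q$ contains at most one point $x$ of $E$. Put $a_i=\xi_i(x)\cdot(P_Q(x)-tf(x))$, and define
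$$\tilde\mu_\omega(v)=\sum_{R\in\mathcal N(\omega)}|P_R-P_Q|_R+\sum_i\frac{|a_i|}{\sigma_i(x)+\delta_Q^\gamma},$$
$$F_\omega=P_Q-\phi\Big(\frac{\cdot-x}{\delta_Q}\Big)\sum_{i:\,\sigma_i(x)\le\delta_Q^\gamma}a_i\,\xi_i(x).$$
The sums over $i$ are omitted if there is no such point $x$.

The correction in $F_\omega$ removes the error in the directions with $\sigma_i\le\delta_Q^\gamma$, at a cost of $C|a_i|\delta_Q^{-\gamma}$ each. In the other directions, $|a_i|/\sigma_i\le2|a_i|/(\sigma_i+\delta_Q^\gamma)$. This proves the first inequality in (12). The second follows from (1) and (2), applied to $F-P_Q$ on $13Q$.

*Case 2: $\omega$ is a tube.* Now $\omega^*$ contains no data. Let $R_-$ and $R_+$ be a smallest and a largest port. Let $s_j=2^j\delta_{R_-}$ for $0\le j\le J$, where $s_J=\delta_{R_+}$. For a port $R$, let $\hat R$ be whichever of $R_\pm$ has sidelength nearer to $\delta_R$ in ratio. By Lemma 1(a), $\delta_{\hat R}\approx\delta_R$. For $|\alpha|<m$, put
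$$a_\alpha=\partial^\alpha(P_{R_-}-P_{R_+})(z),\qquad \kappa_\alpha=\Big(\sum_js_j^{(\gamma-|\alpha|)p'}\Big)^{-1/p'},\qquad \lambda_{\alpha j}=\big(\kappa_\alpha s_j^{\gamma-|\alpha|}\big)^{p'} .$$
Then
$$\sum_j\lambda_{\alpha j}=1,\qquad \sum_j\big(\lambda_{\alpha j}s_j^{|\alpha|-\gamma}\big)^p=\kappa_\alpha^p. \tag{13}$$
Define
$$\tilde\mu_\omega(v)=\sum_\alpha\kappa_\alpha|a_\alpha|+\sum_{R\in\mathcal N(\omega)}|P_R-P_{\hat R}|_R,$$
$$F_\omega(x)=P_{R_+}(x)+\sum_\alpha\frac{a_\alpha}{\alpha!}(x-z)^\alpha\sum_j\lambda_{\alpha j}\,\phi\Big(\frac{x-z}{s_j}\Big).$$
Near any point, all but boundedly many of the cutoffs equal $0$ or $1$. So the sums over $j$ reduce to geometric series and can be evaluated in $C$ operations.

The $m$-th derivatives of $(x-z)^\alpha\phi((x-z)/s_j)$ are supported in $\{s_j\le|x-z|\le2s_j\}$ and have $L^p$ norm at most $Cs_j^{|\alpha|-\gamma}$. By (13), $\|F_\omega\|_{\omega^*}\le C\sum_\alpha\kappa_\alpha|a_\alpha|$.

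On a port $R$, the difference $F_\omega-P_{\hat R}$ involves only those $j$ with $s_j\approx\delta_R$. Here, if $\hat R=R_-$, we use $\sum_j\lambda_{\alpha j}=1$ and write $\phi-1$ in place of $\phi$. So (13) also gives $|F_\omega-P_{\hat R}|_R\le C\sum_\alpha\kappa_\alpha|a_\alpha|$. This proves the first inequality in (12).

For the second, let $\Omega_j=\omega^*\cap\{s_j/C\le|x-z|\le Cs_j\}$ with $C$ large. These are annuli with bounded overlap, and consecutive ones share a cube of size $\approx s_j$. Each port $R$ lies, together with $\hat R$, in $\Omega_0$ or in $\Omega_J$. So (1) gives $|P_R-P_{\hat R}|_R\le Ce_\omega(F,v)$.

By (1), choose $T_j\in\mathcal P$ with $\|F-T_j\|_{L^p(\Omega_j)}\le Cs_j^m\|F\|_{\Omega_j}$. Then
$$|\partial^\alpha(T_j-T_{j+1})(z)|\le Cs_j^{\gamma-|\alpha|}\big(\|F\|_{\Omega_j}+\|F\|_{\Omega_{j+1}}\big).$$
Similarly, the derivatives $\partial^\alpha$ at $z$ of $P_{R_-}-T_0$ and of $P_{R_+}-T_J$ are bounded by $Cs_0^{\gamma-|\alpha|}e_\omega(F,v)$ and $Cs_J^{\gamma-|\alpha|}e_\omega(F,v)$, respectively. Summing and applying Hölder's inequality, we get $\kappa_\alpha|a_\alpha|\le Ce_\omega(F,v)$. ∎

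## II.3 Setup for the Induction Step

We now assume the hypotheses of the Main Lemma. Cells of $Z$ are written $\omega$, and cells of $Z'$ are written $\omega'$. The *parent* of $\omega$ is the cell of $Z'$ that contains $Q_\omega$.

Let $\mathcal S(\omega')$ be the family of all $\omega$ whose parent lies within graph distance $C_3$ of $\omega'$. If $C_3$ is large, then:

**(14)** *The family $\mathcal S(\omega')$ includes every $\omega$ such that $\omega^*$ meets $(\omega')^*$. It has at most $Ck^3$ members. Each $\omega$ belongs to boundedly many such families.*

For the first assertion, note that $\omega^*\cup(\omega')^*$ is connected. By Lemma 2(a) it meets boundedly many cells of $Z'$, and among these are $\omega'$ and the parent of $\omega$. The other assertions follow from Lemmas 1(b) and 2(c).

For a thick cube $R'$ of $Z'$, define
$$\mathcal D(R')=\{\omega:\ \omega^*\cap R'\ne\emptyset,\ r_\omega\le C_2\delta_{R'}\}.$$
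This family has the following properties.

- It contains every cell that has a cube inside $R'$, by Lemma 2(b).
- Each $\omega$ lies in boundedly many of the families $\mathcal D(R')$, by Lemma 2(a).
- If $R'$ is a port of $\omega'$, then $\mathcal D(R')\subset\mathcal S(\omega')$, by (14).

Moreover, let $\omega\in\mathcal D(R')$. The cube $3R'$ contains a ball of radius $\delta_{R'}\ge cr_\omega$ centered in $\omega^*$. Hence $\omega^*\cap3R'$ contains a cube of size $\approx r_\omega$. By the equivalence of norms on $\mathcal P$,
$$\|P\|_{L^p(Q_\omega)}\approx\|P\|_{L^p(\omega^*)}\approx\|P\|_{L^p(\omega^*\cap3R')}\qquad(P\in\mathcal P). \tag{15}$$

By Lemma 1(c), the parents, and hence all these families, can be computed in $C\#Z\log\#Z$ operations.

## II.4 Local Interpolants

Fix $\omega'$, and let $v'=(t,(P'_{R'}))\in V(Z')$. Let $w=(w_R)$ assign a polynomial to each port $R$ of each cell in $\mathcal S(\omega')$. Define
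$$\Phi_{\omega'}(v',w)^p=\sum_{\omega\in\mathcal S(\omega')}\mu_\omega(t,w)^p+\sum_{R'\in\mathcal N(\omega')}\ \sum_{\omega\in\mathcal D(R')}\delta_{R'}^{-mp}\,\|w_{Q_\omega}-P'_{R'}\|_{L^p(Q_\omega)}^p .$$
With the convention of Section I.1, this is a block seminorm with at most $Ck^3$ blocks. It involves boundedly many coordinates of $v'$.

**Lemma 7.** *Given $v'$ and $w$, there is a function $F$ such that*
$$e'_{\omega'}(F,v')^p+\sum_Q\big(|F-w_Q|_Q^p+\|F\|_Q^p\big)\le C\,\Phi_{\omega'}(v',w)^p,$$
*where $Q$ runs over the thick cubes of $Z$ that meet $(\omega')^*$.*

**Proof.** Let $\Omega$ be the union of the CZ cubes of $Z$ that meet $(\omega')^*$. By (14), every cell active on one of these cubes lies in $\mathcal S(\omega')$. For $\omega\in\mathcal S(\omega')$, take $F_\omega$ from (M1) applied to $(t,w)$. Let $F=\sum\theta_\omega F_\omega$.

By (9), the quantity $\mathcal E_{(\omega')^*}(F,t)^p$ and the sum over $Q$ are at most $C\Phi_{\omega'}^p$. It remains to estimate $|F-P'_{R'}|_{R'}$ for a port $R'$ of $\omega'$.

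The cube $R'$ is a union of CZ cubes $Q$ of $Z$, each belonging to a cell $\omega\in\mathcal D(R')$. On such a cube, write
$$F-P'_{R'}=(F-F_\omega)+(F_\omega-w_{Q_\omega})+(w_{Q_\omega}-P'_{R'}).$$
Multiply by $\delta_{R'}^{-m}$, take $L^p$ norms, and sum the $p$-th powers. The first terms are controlled by (9), since $\delta_Q\le\delta_{R'}$. For the others, group together the cubes of each cell. The second terms are then controlled by (6), since $r_\omega\le C_2\delta_{R'}$, and the third terms by (15). ∎

For $v\in V(Z)$, write $v|_{\omega'}$ for the list of those polynomials of $v$ that serve as the variable $w$ in $\Phi_{\omega'}$.

**Lemma 8.** *Let $v\in V(Z)$ and $v'\in V(Z')$ have the same $t$. Then for every $F$,*
$$\sum_{\omega'}\Phi_{\omega'}(v',v|_{\omega'})^p\le C\big(\mu(v)^p+e(F,v)^p+e'(F,v')^p\big).$$

**Proof.** By (14), the terms $\mu_\omega^p$ contribute at most $C\mu(v)^p$. For $\omega\in\mathcal D(R')$, (15) and (6) give
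$$\|P_{Q_\omega}-P'_{R'}\|_{L^p(Q_\omega)}\le C\delta_{R'}^m\,e_\omega(F,v)+C\|F-P'_{R'}\|_{L^p(\omega^*\cap3R')}.$$
The regions $\omega^*$ have bounded overlap, and by (1),
$$\delta_{R'}^{-m}\|F-P'_{R'}\|_{L^p(3R')}\le C\big(\|F\|_{3R'}+|F-P'_{R'}|_{R'}\big).$$
Now sum over $\omega$, $R'$ and $\omega'$, and use (6). ∎

**Proof of (C1).** Apply Lemma 5(b) to each $\Phi_{\omega'}$, and multiply the resulting seminorm by a large constant. We obtain a Euclidean seminorm $\mu'_{\omega'}$ and a linear map $H_{\omega'}$ with
$$C_4\,\Phi_{\omega'}(v',H_{\omega'}v')\le\mu'_{\omega'}(v')\le C\min_w\Phi_{\omega'}(v',w). \tag{16}$$
If $C_4\ge1$ is large enough, then Lemma 7 gives (M1).

To prove (M2), let $F$ and $v'$ be given. By (7), choose $v$ with the same $t$ and with $e(F,v)\le C\mathcal E(F,t)$. Then $\mu(v)\le CA\,\mathcal E(F,t)$ by (M2) for $\mu$. Now (16) and Lemma 8 yield $\mu'(v')\le C_0A\,e'(F,v')$.

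The work is $Ck^C$ for each of at most $C\#Z$ cells. ∎

## II.5 Patching the Local Solutions

Suppose we are given $v'=(t,(P'_{R'}))$ and, for each $\omega'$, a local variable $w^{\omega'}$. We combine them into an element $\Psi(v',(w^{\omega'}))=(t,(P_Q))$ of $V(Z)$, as follows.

Let $Q$ be a thick cube of $Z$, and let $Q'\supset Q$ be the CZ cube of $Z'$ that contains it. Let $J_Q$ denote the Taylor polynomial of degree $m-1$ at $x_Q$. Set
$$P_Q=\sum_{\omega'\text{ active on }Q'}J_Q\big(\theta_{\omega'}\,w_Q^{\omega'}\big).$$
Each $w_Q^{\omega'}$ here is defined, by (14), since $Q\subset(\omega')^*$. The map $\Psi$ is linear. Because $\sum\theta_{\omega'}=1$,
$$\Psi\big(v',(v|_{\omega'})\big)=v\quad\text{whenever $v$ and $v'$ have the same $t$.} \tag{17}$$

**Lemma 9.** *Put $\Phi^p=\sum_{\omega'}\Phi_{\omega'}(v',w^{\omega'})^p$. Then $v=\Psi(v',(w^{\omega'}))$ satisfies $\mu(v)\le CA\,\Phi$.*

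**Proof.** Take $F^{\omega'}$ from Lemma 7, and let $F=\sum\theta_{\omega'}F^{\omega'}$. Lemma 3, applied to $Z'$, gives $\mathcal E(F,t)\le C\Phi$. By (M2), it is enough to show that $\sum_Q|F-P_Q|_Q^p\le C\Phi^p$.

Fix $Q\subset Q'$ as above, and let $\omega_0'$ be the cell containing $Q'$. All sums over $\omega'$ below run over the boundedly many cells active on $Q'$. Put
$$\eta_Q=\sum_{\omega'}\big(|F^{\omega'}-w_Q^{\omega'}|_Q+\|F^{\omega'}\|_Q\big),\qquad W^{\omega'}=w_Q^{\omega'}-w_Q^{\omega'_0}.$$
By Lemma 7, $\sum_Q\eta_Q^p\le C\Phi^p$. On $Q$ we have
$$F-P_Q=\sum_{\omega'}\theta_{\omega'}\big(F^{\omega'}-w_Q^{\omega'}\big)+\sum_{\omega'}(I-J_Q)\big(\theta_{\omega'}W^{\omega'}\big).$$
The first sum contributes at most $\eta_Q$ to $|F-P_Q|_Q$.

For the second sum we use Taylor's theorem, then the equivalence of norms on polynomials, and then (1) on $Q$ together with $\delta_Q\le\delta_{Q'}$:
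$$\begin{aligned}
\big|(I-J_Q)(\theta_{\omega'}W^{\omega'})\big|_Q&\le C\delta_Q^{n/p}\sup_Q\big|\nabla^m(\theta_{\omega'}W^{\omega'})\big|\\
&\le C\sum_{i<m}\delta_{Q'}^{i-m}\|\nabla^iW^{\omega'}\|_{L^p(Q)}\\
&\le C\eta_Q+C\sum_{i<m}\delta_{Q'}^{i-m}\|\nabla^i(F^{\omega'}-F^{\omega_0'})\|_{L^p(Q)} .
\end{aligned}$$
Sum the $p$-th powers, first over the disjoint cubes $Q\subset Q'$ and then over $Q'$. By (8) for $Z'$, the last terms contribute at most $C\Phi^p$. ∎

**Proof of (C2).** Let $\tilde V$ be the space of all $\tilde v=(v',(u^{\omega'}))$, where each $u^{\omega'}$ is a local variable for $\Phi_{\omega'}$. Define
$$\tilde\mu(\tilde v)^p=\mu'(v')^p+\sum_{\omega'}\Phi_{\omega'}(0,u^{\omega'})^p,\qquad T\tilde v=\Psi\big(v',(H_{\omega'}v'+u^{\omega'})\big).$$
By (16) and the triangle inequality,
$$\tilde\mu(\tilde v)^p\approx\sum_{\omega'}\Phi_{\omega'}(v',H_{\omega'}v'+u^{\omega'})^p. \tag{18}$$
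So Lemma 9 gives $\mu(T\tilde v)\le CA\,\tilde\mu(\tilde v)$.

Conversely, let $v\in V(Z)$. Choose $F$ by (10), and then choose $v'$ by (7) applied to $Z'$. Set $u^{\omega'}=v|_{\omega'}-H_{\omega'}v'$. Then $T\tilde v=v$ by (17), and $\tilde\mu(\tilde v)\le C\mu(v)$ by (18) and Lemma 8.

It follows that if $\ell$ is bounded for $\mu$, then $\ell\circ T$ is bounded for $\tilde\mu$, and
$$\tilde\mu^*(\ell\circ T)\ge c\,\mu^*(\ell).$$

The space $\tilde V$ is an $\ell^p$-sum. Restrict $\ell\circ T$ to each summand and apply a $2$-oracle there. This takes one call to the oracle for $\mu'$, and one use of Lemma 5(a) for each $\omega'$. Let $y_i$ be the outputs, and let $b_i\ge0$ be the values of the functional on them. Unless $\ell=0$, the vector
$$\tilde v=\Big(\sum_ib_i^{p'}\Big)^{-1/p}\sum_ib_i^{p'-1}y_i$$
satisfies $\tilde\mu(\tilde v)\le1$ and $\ell(T\tilde v)=(\sum_i b_i^{p'})^{1/p'}\ge\frac12\tilde\mu^*(\ell\circ T)$.

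Returning $T\tilde v/(CA)$ therefore gives a $C'A$-oracle for $\mu$. Apart from the one call for $\mu'$, it uses $Ck^C\#Z$ operations, including those needed to apply $T$ and its transpose. Lemma 4 now yields (C2). ∎

## II.6 Completing the Induction

**Lemma 10.** *After $CN\log N$ operations that depend only on $E$, a $2$-oracle for the model of Lemma 6 can be set up in $CN$ operations. Each call takes $CN$ operations, and the storage is $CN$.*

**Proof.** We apply the Main Lemma repeatedly, starting from $Z_0=E$. At level $j$ we have an $A_j$-model with $A_j\le C^{j+1}$, whatever values of $k$ were used. So there is an integer constant $B$ such that the number of calls in (C2) at level $j$ is at most $I_j=B^{j+1}$.

Set $k_j=2^{j+2}I_j$ and $N_j=\#Z_j$. If $N_j>k_j$, let $Z_{j+1}$ consist of every $k_j$-th point of $Z_j$, so that $2\le N_{j+1}\le2N_j/k_j$. If $N_j\le k_j$, stop, and use Lemma 5(a) as the oracle at this last level.

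One call at level $0$ causes at most $I_0\cdots I_{j-1}$ calls at level $j$. Each of these takes at most $C^{j+1}N_j$ operations, apart from its calls to level $j+1$. By our choice of the $k_j$,
$$I_0\cdots I_{j-1}\,N_j\le N\prod_{i<j}2^{-i-1}=2^{-j(j+1)/2}N .$$
The total work is therefore at most
$$N\sum_jC^{j+1}2^{-j(j+1)/2}\le C'N .$$
The same series bounds the storage and the cost of computing the models. The geometric preprocessing takes $C\sum_jN_j\log N_j\le C'N\log N$ operations. ∎

# Part III. Applications

## III.1 Fitting a Function in $L^{m,p}$

We prove Theorem 5 for $\mathbb X=L^{m,p}$. After a translation and a dilation, which multiplies all tolerances by a common factor, we may assume $E\subset[0,1)^n$. We have $\mathcal J(F)=\mathcal E(F,1)$.

First decide whether some $P\in\mathcal P$ has $\mathcal J(P)=0$. This is a linear system with boundedly many unknowns and at most $DN$ equations, so it takes $CN$ operations. If there is such a $P$, return $F=P$ and $M=0$.

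Otherwise, let $\mu$ be the model of Lemma 6, and put
$$M_0=\min\{\mu(v):\ t=1\}.$$
By (7), (M2) and (10), we have $M_0\approx\inf\mathcal J$. Also $M_0>0$, since otherwise (10) would produce a polynomial with $\mathcal J=0$.

So the functional $\ell(v)=t$ is bounded, and $\mu^*(\ell)=1/M_0$. Call the oracle of Lemma 10 once, and divide its output by the value of $t$. We obtain $v$ with $t=1$ and $M:=\mu(v)\le2M_0$.

Let $F=\sum\theta_\omega F_\omega$, with $F_\omega$ as in Lemma 6. By Lemma 3, $\mathcal J(F)\le CM$. To evaluate the derivatives of $F$ at a point, find by Lemma 1(c) the CZ cube containing it, the cubes that touch this cube, and their cells. Then evaluate boundedly many explicit terms. This takes $C\log N$ operations. ∎

## III.2 Analogues for $W^{m,p}$

We now prove Theorem 5 for $\mathbb X=W^{m,p}$. For $\nu\in\mathbb Z^n$, let
$$E_\nu=E\cap B(\nu,1),\qquad Y_\nu=\nu+\{3,\dots,m+2\}^n .$$
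The nonempty sets $E_\nu$ can be listed by sorting, and $\sum_\nu\#E_\nu\le CN$.

For each nonempty $E_\nu$, consider the $L^{m,p}$ problem on $E_\nu\cup Y_\nu$. It has the given data on $E_\nu$, and $f=0$ and $\sigma_i=0$ on $Y_\nu$. Let $M_\nu$ be its infimum. We claim that
$$\inf\mathcal J^p\approx\sum_\nu M_\nu^p. \tag{19}$$

Given $F\in W^{m,p}$, multiply it by a cutoff that equals $1$ on $B(\nu,1)$ and is supported in $B(\nu,2)$. This gives a competitor for the $\nu$-th problem. Hence $\sum_\nu M_\nu^p\le C\mathcal J(F)^p$.

Conversely, let $F_\nu$ be competitors for the local problems, with $F_\nu=0$ when $E_\nu$ is empty. No nonzero polynomial in $\mathcal P$ vanishes on $Y_\nu$. So (1) and (2) give
$$\|F_\nu\|_{W^{m,p}(B(\nu,1))}\le C\|\nabla^mF_\nu\|_{L^p}.$$
Let $\chi_\nu\ge0$ be a piecewise polynomial $C^m$ partition of unity, formed of translates of one function, with $\chi_\nu$ supported in $B(\nu,1)$. Set $F=\sum\chi_\nu F_\nu$. By the convexity of $[\,\cdot\,]_x^p$, the quantity $\mathcal J(F)^p$ is at most $C$ times the sum of the $p$-th powers of the local costs. This proves (19).

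Computing each $F_\nu$ as in Section III.1 completes the proof of Theorem 5, and with it the proofs of Theorems 2 and 3. ∎

## III.3 Kernel Matrices

We prove Theorem 4. Take $p=2$, $D=1$, and $\sigma=\sqrt\lambda$ at every point of $E$. Let $\|\cdot\|_{\mathsf k}$ be the given Hilbert norm. For $y\in\mathbb R^N$, regarded as a function on $E$, we have the standard identity
$$y^TG^{-1}y=\min_F\Big(\|F\|_{\mathsf k}^2+\lambda^{-1}\sum_{x\in E}|F(x)-y(x)|^2\Big).$$

Form the models of Lemma 6 for the local problems of Section III.2, with $f=y$ and $t=1$. Collect all their polynomials into one vector $P$. The formulas in Lemma 6 show that the sum of the squares of the model seminorms has the form
$$|XP-Wy|^2,$$
where $X$ and $W$ have at most $CN$ nonzero entries and do not depend on $y$. The matrix $W$ has boundedly many nonzero entries in each row and column. All CZ cubes have sidelength at least $ch$, so each entry is at most $C\tau^{-1/2}$. Thus $\|W\|^2\le C/\tau$.

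Let $P_y$ minimize $|XP-Wy|$, and define
$$\mathsf My=W^T(Wy-XP_y).$$
Then $\mathsf M$ is a symmetric matrix, and $y^T\mathsf My=\min_P|XP-Wy|^2$. By Section III.1 and (19),
$$c\,G^{-1}\le\mathsf M\le C\,G^{-1}. \tag{20}$$

We apply $\mathsf M$ approximately as follows. Lemma 10 with $f=0$, used for each $\nu$ and combined as in Section II.5, gives a $2$-oracle for the seminorm $|XP|$ at a cost of $CN$ per call. Start with $P=0$. Apply the oracle to the functional $U\mapsto(Wy-XP)\cdot XU$, whose dual norm is $|X(P_y-P)|$. Then minimize $|XP-Wy|$ along the direction returned. This multiplies $|X(P_y-P)|^2$ by at most $\frac34$.

After $j$ such steps, the vector $\tilde{\mathsf M}(y)=W^T(Wy-XP)$ satisfies
$$|\tilde{\mathsf M}(y)-\mathsf My|\le C\tau^{-1}(3/4)^{j/2}|y|. \tag{21}$$

Now start from $a=0$ and iterate
$$a\mapsto a+s\,\tilde{\mathsf M}(b-Ga),$$
where $s>0$ is a small constant. Put $u=G^{-1}b-a$. With $\mathsf M$ in place of $\tilde{\mathsf M}$, (20) shows that each step would multiply $\|u\|_G$ by at most $1-c$. Since $\|G\|\le CN$, (21) gives
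$$\|\tilde{\mathsf M}(Gu)-\mathsf MGu\|_G\le CN\tau^{-1}(3/4)^{j/2}\|u\|_G .$$
With $j\ge C\log(2+N/\tau)$, each step therefore multiplies $\|u\|_G$ by at most $1-c/2$.

So $C\log(1/\epsilon)$ steps suffice. Each uses one multiplication by $G$ and $CN\log(2+N/\tau)$ other operations. As $\tau\le2$, this bound also absorbs the preprocessing. ∎

## References

1. S. Arya, D. Mount, N. Netanyahu, R. Silverman and A. Wu, An optimal algorithm for approximate nearest neighbor searching in fixed dimensions, *J. ACM* 45 (1998).
2. O. Axelsson and P. Vassilevski, Algebraic multilevel preconditioning methods I, *Numer. Math.* 56 (1989).
3. U. Betke and M. Henk, Approximating the volume of convex bodies, *Discrete Comput. Geom.* 10 (1993).
4. P. Callahan and S. R. Kosaraju, A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields, *J. ACM* 42 (1995).
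5. J. Carruth and A. Israel, An example related to Whitney's extension problem for $L^{2,p}(\mathbb R^2)$ when $1<p<2$, preprint.
6. M. Drake, C. Fefferman, K. Ren and A. Skorobogatova, Sobolev extension in a simple case, preprint.
7. C. Fefferman, A. Israel and G. K. Luli, Sobolev extension by linear operators, *J. Amer. Math. Soc.* 27 (2014).
8. C. Fefferman, A. Israel and G. K. Luli, Fitting a Sobolev function to data I, II, III, *Rev. Mat. Iberoam.* 32 (2016).
9. C. Fefferman, A. Israel and G. K. Luli, Finiteness principles for smooth selection, *Geom. Funct. Anal.* 26 (2016).
10. C. Fefferman and B. Klartag, Fitting a $C^m$-smooth function to data I, *Ann. of Math.* 169 (2009); II, *Rev. Mat. Iberoam.* 25 (2009).
11. C. Fefferman and A. Israel, *Fitting Smooth Functions to Data*, CBMS Regional Conference Series 135, Amer. Math. Soc., 2020.
12. L. Greengard and V. Rokhlin, A fast algorithm for particle simulations, *J. Comput. Phys.* 73 (1987).
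13. S. Har-Peled, *Geometric Approximation Algorithms*, Amer. Math. Soc., 2011.
14. A. Israel, A bounded linear extension operator for $L^{2,p}(\mathbb R^2)$, *Ann. of Math.* 178 (2013).
15. I. Koutis and G. Miller, A linear work, $O(n^{1/6})$ time, parallel algorithm for solving planar Laplacians, *Proc. SODA* (2007).
16. S. Nepomnyaschikh, Mesh theorems on traces, normalizations of function traces and their inversion, *Soviet J. Numer. Anal. Math. Modelling* 6 (1991).
17. *Planar Sobolev Extension and Trace*, preprint, arXiv:2612.16956 (2026).
18. F. Schäfer, T. J. Sullivan and H. Owhadi, Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity, *Multiscale Model. Simul.* 19 (2021).
19. D. Spielman and S.-H. Teng, Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems, *SIAM J. Matrix Anal. Appl.* 35 (2014).
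20. N. Spillane, V. Dolean, P. Hauret, F. Nataf, C. Pechstein and R. Scheichl, Abstract robust coarse spaces for systems of PDEs via generalized eigenproblems in the overlaps, *Numer. Math.* 126 (2014).
21. X.-C. Tai and J. Xu, Global and uniform convergence of subspace correction methods for some convex optimization problems, *Math. Comp.* 71 (2002).
22. H. Whitney, Analytic extensions of differentiable functions defined in closed sets, *Trans. Amer. Math. Soc.* 36 (1934).
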